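# Ill-posedness at every order, and convergence, of the Craig–Sulem hierarchy of full dispersion models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Truncating the Taylor expansion of the Dirichlet-to-Neumann operator at order $M$ gives Hamiltonian models with the exact dispersion relation of water waves. They underlie the high-order spectral method. We prove that none of them is well-posed: for every $M\ge1$, a generic smooth datum on $\mathbb R^d$ gives rise to no solution in a high Sobolev space, on any time interval. This proves the conjecture of Ambrose, Bona and Nicholls on the quadratic and cubic models and extends it to all orders. The same conclusion holds for a full dispersion Green–Naghdi system of Emerald. We then prove that the hierarchy nevertheless converges. With a smooth filter at wavenumber $K$, and an order $M$ at least proportional to $\log K$, its solutions tend to those of the water waves equations. The accuracy is spectral in $K$ and geometric in $M$.

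## 1 Introduction

### 1.1 Motivations

A full dispersion model simplifies the nonlinear terms of the water waves equations and keeps their linear part, an idea due to Whitham [23]. Emerald [9] obtained the first consistency estimates that show a gain over the classical shallow water models. He observed that such models need not inherit the well-posedness of their linearization at rest, and he left the question open for one of his Green–Naghdi systems. Several full dispersion systems are now known to be well-posed and have been justified, see [6, 10, 18]. Each has a fixed order of precision.

The systematic way to raise the precision is the expansion of Craig and Sulem [5]. It is closely related to the high-order spectral method of [7, 22], see [20], which is a standard tool for simulating nonlinear seas. Two basic questions about it have remained open.

The first is whether the truncated systems are well-posed. Ambrose, Bona and Nicholls [1] gave analytical and numerical evidence that the quadratic and cubic ones are not. Duchêne and Melinand [8] identified a destabilizing term in the quadratic system and argued that it makes the system ill-posed. To our knowledge no proof is available at any order.

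The second is whether the method converges. It is shown in [8] that a suitably placed filter makes the quadratic system well-posed. The extension to higher orders, and thus to arbitrary accuracy, is left open there. Convergence is known for a different discretization, the boundary integral method [2].

We answer both questions, and also the question of [9].

### 1.2 Well-posedness and convergence problems

The horizontal variable $X$ belongs to $\mathbb X$, which is $\mathbb R^d$ or a flat torus, with $d=1,2$. The bottom is flat. The nonlinearity and shallowness parameters $\epsilon,\mu>0$ of [9, 13] are fixed. The scaling $(t,X,\zeta,\psi)\to(t/\sqrt\mu,X/\sqrt\mu,\epsilon\zeta,\epsilon\psi/\sqrt\mu)$ then reduces all the systems below to the case $\epsilon=\mu=1$. The water waves equations read

$$
\begin{cases}\partial_t\zeta-G[\zeta]\psi=0,\\ \partial_t\psi+\zeta+\frac12|\nabla\psi|^2-\frac12(1+|\nabla\zeta|^2)B^2=0.\end{cases}\tag{1.1}
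$$

Here $\zeta$ is the surface elevation, $\psi$ is the surface value of the velocity potential, and $G[\zeta]$ is the Dirichlet-to-Neumann operator. The vertical and horizontal velocities at the surface are

$$
B=\frac{G[\zeta]\psi+\nabla\zeta\cdot\nabla\psi}{1+|\nabla\zeta|^2},\qquad V=\nabla\psi-B\nabla\zeta .
$$

The Hamiltonian is $\frac12|\zeta|_2^2+\mathcal K(\zeta,\psi)$, with $\mathcal K=\frac12(\psi,G[\zeta]\psi)$.

**Notations 1.1.**

- $(\cdot,\cdot)$ and $|\cdot|_2$ are the scalar product and norm of $L^2$. We set $\Lambda^s=(1-\Delta)^{s/2}$ and $|\zeta|_W=|\zeta|_\infty+|\nabla\zeta|_\infty$.
- $H^\infty=\bigcap_sH^s$ is a Fréchet space. A subset is *residual* in an open set if it contains a countable intersection of dense open subsets of that set.
- For a series in powers of $\zeta$, $[\cdot]_j$ is the part of degree $j$, and $[\cdot]_{\le j}$ is the sum of the parts of degree at most $j$ (zero if $j<0$). We write $G_j=[G]_j$ and $B_j=[B]_j$. In particular $G_0=|D|\tanh|D|$.
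- For smooth compactly supported cutoffs, $\chi\prec\chi'$ means that $\chi'=1$ near $\operatorname{supp}\chi$.

**Definition 1.2.** The Craig–Sulem system of order $M\geq1$ is the Hamiltonian system associated with $\frac12|\zeta|_2^2+[\mathcal K]_{\le M}$:

$$
\begin{cases}\partial_t\zeta-[G]_{\le M}\psi=0,\\ \partial_t\psi+\zeta+\big[\frac12|\nabla\psi|^2-\frac12(1+|\nabla\zeta|^2)B^2\big]_{\le M-1}=0.\end{cases}\tag{1.2}
$$

In infinite depth the system is the same, with $G_0$ replaced by $|D|$ in the recursion (2.2) below.

The models of [1] are the cases $M=1,2$. Our first result covers every order.

**Theorem 1.3.** *Let $M\ge1$, and let the depth be finite or infinite. There are an integer $s_0=s_0(M,d)$ and an open set $\mathcal O_M\subset H^\infty(\mathbb X)^2$ with the following properties.*

1. *For every datum in a residual subset of $\mathcal O_M$ and every $T>0$, system (1.2) has no solution in $L^\infty([0,T];H^{s_0})$ and none in $L^\infty([-T,0];H^{s_0})$.*
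2. *The set $\mathcal O_M$ is dense if $\mathbb X=\mathbb R^d$ or if $M\le3$. In all cases there is a datum $U$ such that $\tau U\in\mathcal O_M$ for all small $\tau>0$.*

Thus existence itself fails, for arbitrarily small smooth data, even if one allows the loss of all derivatives beyond the first $s_0$.

We now define the discretization. Fix an even function $\omega\in C_c^\infty(\mathbb R^d;[0,1])$, equal to $1$ near $0$ and supported in $|\xi|\le1/2$. For $K\ge1$ set

$$
J_K=\omega(D/K),\qquad P_K=\mathbf 1_{|D|\le K},\qquad c_\omega=1+\sup_\xi|\xi||\nabla\omega(\xi)| .
$$

**Definition 1.4.** The filtered scheme is the Hamiltonian system on $E_K=(P_KL^2)^2$ associated with $\frac12|\zeta|_2^2+[\mathcal K]_{\le M}(J_K\zeta,\psi)$:

$$
\partial_t\zeta=P_K[G]_{\le M}[J_K\zeta]\psi,\qquad \partial_t\psi=-\zeta-J_K\big(\delta_\zeta[\mathcal K]_{\le M}\big)(J_K\zeta,\psi).\tag{1.3}
$$

Given $U_0=(\zeta_0,\psi_0)$, we denote by $U^{M,K}$ its solution with datum $P_KU_0$.

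On a torus, (1.3) is a finite system of ordinary differential equations with an explicit polynomial right-hand side. The position of the filter is the one proposed in [8] for $M=1$.

**Hypotheses 1.5.** The depth is finite, $U=(\zeta,\psi)\in C([0,T];H^\infty)$ solves (1.1) with datum $U_0$, and for some $\theta\in(0,1)$,

$$
\sup_{[0,T]}|\zeta|_W<\tfrac25\theta,\qquad \sup_{[0,T]\times\mathbb X}\big(|\partial_tB|+c_\omega|V||\nabla B|\big)<1 .
$$

The first condition places $\zeta$ in a ball where the expansion converges. The second strengthens the Rayleigh–Taylor condition $1+\partial_tB+V\cdot\nabla B>0$.

**Theorem 1.6.** *Under Hypotheses 1.5 there is $K_0$ such that, whenever*

$$
K\ge K_0\quad\text{and}\quad M\ge(2d+6)\frac{\log K}{\log(1/\theta)},
$$

*the solution $U^{M,K}$ exists on $[0,T]$. Moreover, for all $s,n\ge0$,*

$$
\sup_{[0,T]}|U^{M,K}-U|_{H^s}\le C\big(K^{-n}+K^{s+\frac{d+3}2}\theta^M\big),
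$$

*where $C$ is independent of $M$ and $K$.*

The order does have to grow with the resolution.

**Corollary 1.7.** *Fix $M$ and a datum in the residual set of Theorem 1.3. For every $T>0$, the quantity $\sup_{[0,T]}|U^{M,K}|_{H^{s_0}}$ tends to infinity as $K\to\infty$. It is understood to be infinite if the solution does not reach time $T$.*

The last result concerns two shallow water models. Let $h=1+\zeta$, $\mathrm F_1=\tanh|D|/|D|$ and $\mathrm F_2=3(1-\mathrm F_1)/|D|^2$. The first full dispersion Green–Naghdi system of [9] is

$$
\begin{cases}\partial_t\zeta+\nabla\cdot(h\nabla\psi)+\frac16\big(\Delta\mathrm F_2(h^3\Delta\psi)+\Delta(h^3\mathrm F_2\Delta\psi)\big)=0,\\ \partial_t\psi+\zeta+\frac12|\nabla\psi|^2-\frac12h^2(\mathrm F_2\Delta\psi)\Delta\psi=0.\end{cases}\tag{1.4}
$$

The Whitham–Boussinesq system without regularizing multipliers is

$$
\partial_t\zeta+\mathrm F_1\Delta\psi+\nabla\cdot(\zeta\nabla\psi)=0,\qquad\partial_t\psi+\zeta+\tfrac12|\nabla\psi|^2=0.\tag{1.5}
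$$

It is expected to be ill-posed when $\zeta$ takes negative values [11]. It is well-posed when $\zeta$ has a positive lower bound [19].

**Theorem 1.8.** *The first assertion of Theorem 1.3 holds, for some $s_0$, in the following two cases:*

- *for (1.4), in the dense open set of data with $h^2(1-\mathrm F_1)\psi\not\equiv0$;*
- *for (1.5), in the open set of data with $\inf\zeta<0$, which is dense if $\mathbb X=\mathbb R^d$.*

**Remark 1.9.** The idea that solvability of a non-hyperbolic nonlinear problem forces extra regularity on part of the datum comes from Métivier [15], see also [14]. Here the systems are nonlocal and the solution has only a fixed finite regularity, so this regularity must be gained locally and repeatedly. The proof of Theorem 1.6 follows Strang's principle [21] that high-order consistency and linear stability imply convergence. It uses the good unknown of [12].

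**Remark 1.10.** We do not prove that $M\gtrsim\log K$ is necessary for convergence, only that a fixed $M$ fails. Theorem 1.6 does not cover the scheme with a sharp cutoff alone, and its constants are not claimed to be uniform in $\mu$. We do not know whether $\mathcal O_M$ is dense on a torus when $M\ge4$.

### 1.3 Outline

In Section 2 we compute the principal symbol of the linearization of (1.2) and find points where it has an unstable eigenvalue. In Section 3 we prove a general non-existence criterion and deduce Theorem 1.3 and Corollary 1.7. Section 4 contains the proof of Theorem 1.6, and Section 5 that of Theorem 1.8. The appendix gathers the tools we use.

## 2 Linearization of the truncated systems

### 2.1 Expansion of the Dirichlet-to-Neumann operator

The analyticity of $G$ is classical [4, 17]. We need a version with an explicit radius.

**Lemma 2.1.** *In finite depth, $\zeta\mapsto G[\zeta]\in\mathcal L(H^{1/2},H^{-1/2})$ extends to a bounded holomorphic map on the complex ball $|\zeta|_W<2/5$. Consequently, for complex $\zeta$ and $\psi$,*

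$$|[\mathcal K]_j(\zeta,\psi)|\le C\big(\tfrac52|\zeta|_W\big)^j|\psi|_{H^{1/2}}^2 .$$

*Proof.* Straighten the fluid domain onto $\mathcal S=\mathbb X\times(-1,0)$ by the map $(X,z)\mapsto(X,z+(z+1)\zeta)$. Then

$$
\int_{\mathbb X}\psi'\,G[\zeta]\psi=\int_{\mathcal S}(I+Q)\nabla_{X,z}\phi\cdot\nabla_{X,z}\phi',\qquad
Q=\begin{pmatrix}\zeta I_d&-(z+1)\nabla\zeta\\-(z+1)\nabla\zeta^T&\frac{(z+1)^2\nabla\zeta\cdot\nabla\zeta-\zeta}{1+\zeta}\end{pmatrix}.
$$

Here $\phi'$ is any $H^1$ extension of $\psi'$, and $\phi$ is the extension of $\psi$ for which the right-hand side vanishes when $\psi'=0$.

Put $a=|\zeta|_\infty$ and $b=|\nabla\zeta|_\infty$. If $a+b<2/5$, then

$$\|Q\|\le b+\frac{a+b^2}{1-a}\le\tfrac53(a+b)<\tfrac23 .$$

The Lax–Milgram theorem therefore gives $\phi$ as a bounded holomorphic function of $\zeta$. The last claim is Cauchy's inequality for $\tau\mapsto\mathcal K(\tau\zeta,\psi)$. ∎

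The shape derivative formula [13, Theorem 3.21] states that

$$
d_\zeta G[\zeta](\dot\zeta)\psi=-G[\zeta](B\dot\zeta)-\nabla\cdot(V\dot\zeta).\tag{2.1}
$$

Taking $\dot\zeta=\zeta$ and comparing degrees gives

$$
(j+1)G_{j+1}\psi=-\sum_{i+k=j}G_i(\zeta B_k)-\nabla\cdot(\zeta[V]_j).\tag{2.2}
$$

We have $\delta_\psi\mathcal K=G\psi$ and $\delta_\zeta\mathcal K=\frac12|\nabla\psi|^2-\frac12(1+|\nabla\zeta|^2)B^2$. By (2.1), their variations in the direction $(\dot\zeta,\dot\psi)$ are

$$
\begin{aligned}d(\delta_\psi\mathcal K)&=G(\dot\psi-B\dot\zeta)-\nabla\cdot(V\dot\zeta),\\ d(\delta_\zeta\mathcal K)&=V\cdot\nabla\dot\psi-BG(\dot\psi-B\dot\zeta)+B(\nabla\cdot V)\dot\zeta.\end{aligned}\tag{2.3}
$$

Read degree by degree, (2.1) and (2.3) are identities between finite combinations of $G_0$, derivatives and products. They hold with $G_0=|D|\tanh(H_0|D|)$ for every depth $H_0$. This symbol tends uniformly to $|\xi|$ as $H_0\to\infty$, so they hold in infinite depth too.

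### 2.2 Principal symbol

**Definition 2.2.** A Fourier multiplier is *admissible* if it preserves real functions and its symbol is locally bounded, smooth for large $|\xi|$, and classical of integer order. An *expression* is a map obtained from the components of $U$ by finitely many linear combinations, products and admissible multipliers. Its *weight* $p$ is the sum of the positive parts of the orders of all the multipliers that occur.

For $s>p+d/2$, an expression is a continuous polynomial map $H^s\to H^{s-p}$. It is also weakly sequentially continuous, because weak convergence in $H^\sigma$, $\sigma>d/2$, implies locally uniform convergence.

For $U\in H^\infty$, the differential of an expression at $U$ is a sum of compositions of multipliers and multiplications. Up to a smoothing operator, it is therefore a classical pseudodifferential operator. Each homogeneous component of its symbol is a finite sum $\sum_if_i[U](X)q_i(\xi)$, where each $f_i$ is a constant or an expression.

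**Definition 2.3.** Let $\mathcal N$ be a pair of expressions in $U=(U_1,U_2)$. The system $\partial_tU=\mathcal N(U)$ has *order* $m\ge1$ if, for every $U\in H^\infty$, the symbol of $d\mathcal N(U)$ has no component of degree greater than $m$. Its component of degree $m$ is denoted by $A_U(X,\xi)$.

A point $X_0$ is *unstable* for $U$ if, for every $\xi\ne0$, the matrix $A_U(X_0,\xi)$ has one eigenvalue with positive real part and one with negative real part. We write $\mathcal O$ for the set of $U\in H^\infty$ that have an unstable point. This set is open.

By (2.2), system (1.2) is given by expressions. The formula for $G_j$ contains up to $j+1$ derivatives of $\psi$, but cancellations lower its order to one. Let

$$
\ell(X,\xi)=\sqrt{(1+|\nabla\zeta|^2)|\xi|^2-(\nabla\zeta\cdot\xi)^2}.
$$

**Lemma 2.4.** *For $\zeta\in H^\infty$, the operator $G_j[\zeta]$ has order one, and its symbol of degree one is $[\ell]_j$.*

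*Proof.* The homogeneous components of the symbol do not depend on the depth, so we take the depth to be finite. Let $a\in C_c^\infty$, let $k\ne0$ be a frequency (in the dual lattice if $\mathbb X$ is a torus), and let $e_N=ae^{iNk\cdot X}$.

By Lemma 2.1, the functions $\tau\mapsto N^{-1}\int\overline{e_N}\,G[\tau\zeta]e_N$ are holomorphic and uniformly bounded on a disc centred at $0$. For real $\tau$, Proposition A.1 shows that they converge to $\int\ell_\tau(X,k)|a|^2$, where $\ell_\tau$ is the symbol associated with $\tau\zeta$. By Vitali's theorem their Taylor coefficients converge as well:

$$
N^{-1}\int\overline{e_N}\,G_je_N\longrightarrow\int[\ell]_j(X,k)|a|^2 .
$$

Since $G_j$ is classical and $a,k$ are arbitrary, this excludes components of degree greater than one. It also identifies the component of degree one. ∎

**Proposition 2.5.** *System (1.2) has order one, and*

$$
A_U=-i\,[V]_{\le M-1}\cdot\xi\;I_2+\begin{pmatrix}-\beta&\alpha\\-\gamma&\beta\end{pmatrix},
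$$

*where $\alpha=[\ell]_{\le M}$, $\beta=[\ell B]_{\le M-1}$ and $\gamma=[\ell B^2]_{\le M-2}$. In particular, $X_0$ is unstable if and only if*

$$
\mathcal D_M(X_0,\xi):=\beta^2-\alpha\gamma>0\quad\text{for all }\xi\ne0 .
$$

*Proof.* Each differentiation with respect to $\zeta$ lowers the degree by one. The second variation of $[\mathcal K]_{\le M}$ is thus obtained by truncating (2.3) as follows:

- the coefficient of $\dot\psi$ in the first line, at degree $M$;
- the two mixed coefficients, at degree $M-1$;
- the coefficient of $\dot\zeta$ in the second line, at degree $M-2$.

Lemma 2.4 then gives $A_U$. Its eigenvalues are $-i[V]_{\le M-1}\cdot\xi\pm\sqrt{\mathcal D_M}$. ∎

For the water waves equations the discriminant is $(\ell B)^2-\ell\cdot\ell B^2=0$. Truncation destroys this cancellation. For $M=1$ one finds $\mathcal D_1=|\xi|^2(G_0\psi)^2$, which corresponds to the destabilizing term of [8].

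### 2.3 Existence of unstable points

Let $\mathcal O_M$ be the set $\mathcal O$ associated with (1.2). We shall use the following consequence of the maximum principle and Hopf's lemma:

$$
f\in C_c^\infty,\quad f\ge0,\quad f\not\equiv0\quad\Longrightarrow\quad G_0f<0\ \text{ outside }\operatorname{supp}f.\tag{2.4}
$$

**Proposition 2.6.** *The second assertion of Theorem 1.3 holds.*

*Proof.* If $M=1$, every datum with $G_0\psi\not\equiv0$ belongs to $\mathcal O_1$, and the claim follows. Let $n=M-1\ge1$, and fix a point $X_0$.

**Step 1.** We find $\zeta$, vanishing near $X_0$, and $\psi$ such that $B_n(X_0)\ne0$.

Take nonnegative, nonzero bump functions $\zeta_1,\dots,\zeta_n,\psi$ whose supports are pairwise disjoint and avoid $X_0$. Put $\zeta=\sum\tau_i\zeta_i$. When $\tau_i=0$, the function $\zeta$ vanishes near $\operatorname{supp}\zeta_i$. So for every $f$ vanishing near $\operatorname{supp}\zeta_i$, formula (2.1) gives

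$$
\partial_{\tau_i}G[\zeta]f=-G[\zeta]\big(\zeta_iG[\zeta]f\big)\quad\text{at }\tau_i=0 .
$$

Applying this rule for $i=1,\dots,n$ in turn, we obtain

$$
\partial_{\tau_1}\cdots\partial_{\tau_n}G_n[\zeta]\psi=(-1)^n\sum_{\pi}G_0\zeta_{\pi(1)}G_0\cdots\zeta_{\pi(n)}G_0\psi ,
$$

where the sum runs over all permutations. By (2.4), all the terms have the same strict sign at $X_0$. Hence $B_n(X_0)=G_n[\zeta]\psi(X_0)$ is nonzero for some $(\tau_i)$.

**Step 2.** We modify $\psi$ so that $[B^2]_n(X_0)>0$.

Let $\psi_N=N^{-1}a\cos(Nk\cdot(X-X_0))$, where $a$ is a bump function with $a(X_0)=1$. Then $G_0\psi_N(X_0)\to|k|$. For $j\ge1$, each term of (2.2) contains a multiplication by $\zeta$. Hence $\chi G_j[\zeta]$ is smoothing when $\chi$ is supported close to $X_0$, and $G_j\psi_N(X_0)\to0$.

By adding a multiple of $\psi_N$ to $\psi$, we can therefore bring $B_0(X_0)$ close to any prescribed value while changing $B_1(X_0),\dots,B_n(X_0)$ as little as we wish. Since

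$$[B^2]_n=2B_0B_n+\sum_{0<i<n}B_iB_{n-i}\qquad\text{and}\qquad B_n(X_0)\ne0,$$

we can make $[B^2]_n(X_0)$ positive.

At $X_0$ we have $\nabla\zeta=0$, so $\ell=|\xi|$. For the datum $\tau U=(\tau\zeta,\tau\psi)$ this yields

$$
\mathcal D_M(X_0,\xi)=|\xi|^2\sum_{\substack{i,j\le n\\ i+j\ge n}}\tau^{i+j+2}B_iB_j=\tau^{n+2}|\xi|^2\big([B^2]_n(X_0)+O(\tau)\big).
$$

Thus $\tau U\in\mathcal O_M$ for all small $\tau>0$.

**Step 3.** Density on $\mathbb R^d$.

Let $U'$ be any datum, and fix a small $\tau$. As $|Y|\to\infty$, the function $U'(\cdot+Y)+\tau U$ converges weakly to $\tau U$ in every $H^s$. By weak continuity, the coefficients of the symbol converge at $X_0$. So $X_0+Y$ is unstable for $U'+\tau U(\cdot-Y)$ when $|Y|$ is large. As $\tau$ is arbitrarily small, $\mathcal O_M$ is dense.

**Step 4.** Density on a torus for $M=2,3$.

Take any datum with $\psi$ nonconstant. The function $B_0=G_0\psi$ is nonzero and has zero mean, so it vanishes at some point $X_0$. Since $[\ell]_1=0$, we have $\gamma=0$ at $X_0$, and

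$$\mathcal D_M(X_0,\xi)=|\xi|^2(B_1+\dots+B_{M-1})^2(X_0).$$

For fixed $\psi$, the sum $(B_1+\dots+B_{M-1})(X_0)$ is a polynomial in $\zeta$. Its linear part is $(-G_0(\zeta B_0)-\zeta\Delta\psi)(X_0)$. By (2.4), this is nonzero for $\zeta=aB_0$, where $a\ge0$ is a bump function vanishing near $X_0$ and $aB_0\not\equiv0$. A nonzero polynomial is nonzero on a dense set, which ends the proof. ∎

## 3 Non-existence of solutions

### 3.1 A general criterion

**Proposition 3.1.** *Let $\partial_tU=\mathcal N(U)$ be a system of order $m$ in the sense of Definition 2.3. There is an integer $s_0$ such that, for every datum in a residual subset of $\mathcal O$ and every $T>0$, the system has no solution in $L^\infty([0,T];H^{s_0})$ and none in $L^\infty([-T,0];H^{s_0})$.*

*Proof.* The system with right-hand side $-\mathcal N$ has the same set $\mathcal O$, so it suffices to treat positive times. Write $A_U=\sum_if_i[U](X)q_i(\xi)$. Take $s_0$ as in Lemma A.3. Increase it if necessary so that, along any solution bounded in $H^{s_0}$, the functions $f_i[U]$ are Lipschitz in $(t,X)$.

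For $R\in\mathbb N^*$, let $\mathcal F_R$ be the set of data in $H^\infty$ that admit a solution on $[0,1/R]$ with $|U(t)|_{H^{s_0}}\le R$. We show that $\mathcal F_R$ is closed and has no interior point in $\mathcal O$. The proposition then follows by taking the union over $R$.

**Step 1.** The set $\mathcal F_R$ is closed.

A sequence of such solutions is uniformly Lipschitz in time with values in $H^{s_0-p}$, where $p$ is the weight of $\mathcal N$. By Ascoli's theorem, a subsequence converges weakly in $H^{s_0}$ at every time. Weak continuity of $\mathcal N$ and dominated convergence allow us to pass to the limit in $U(t)=U(0)+\int_0^t\mathcal N(U)$.

**Step 2.** We freeze the coefficients.

Suppose that $U_*\in\mathcal O$ is an interior point of $\mathcal F_R$, with unstable point $X_0$. Then there is $S\ge s_0$ such that every $U_0\in H^\infty$ close enough to $U_*$ in $H^S$ belongs to $\mathcal F_R$.

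Let $A_*(\xi)=A_{U_*}(X_0,\xi)$. Let $\lambda_\pm(\xi)$ be its eigenvalues, with $\pm\operatorname{Re}\lambda_\pm>0$, and let $\Pi_\pm(\xi)$ be its spectral projectors. The Hermitian matrix $\mathfrak S=\Pi_+^*\Pi_+-\Pi_-^*\Pi_-$ is homogeneous of degree zero. For some $c>0$ it satisfies

$$
\mathfrak SA_*+A_*^*\mathfrak S=2\operatorname{Re}\lambda_+\,\Pi_+^*\Pi_+-2\operatorname{Re}\lambda_-\,\Pi_-^*\Pi_-\ge4c|\xi|^m.\tag{3.1}
$$

Choose a cutoff $\chi_*$, equal to $1$ near $X_0$ and with small support, and a small time $t_*\le1/R$. Shrink the $H^S$ neighbourhood of $U_*$. Then the functions $\chi_*(f_i[U(t)]-f_i[U_*](X_0))$ are as small as we wish in $L^\infty$, for $t\le t_*$ and for all the solutions considered. By Proposition A.2(a) we may therefore assume that

$$
2\big|(\mathfrak S(D)T_{\chi_*(A_{U(t)}-A_*)}w,w)\big|\le c|w|_{H^{m/2}}^2\qquad\text{for all }w .\tag{3.2}
$$

**Step 3.** A local gain of half a derivative.

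Let $\sigma\ge s_0$, $s=\sigma-\frac{m-1}2$, $\chi\prec\chi'\prec\chi_*$ and $0<t_1<t_2\le t_*$. We claim that

$$
(\mathfrak S(D)\Lambda^s\chi U_0,\Lambda^s\chi U_0)+c\int_0^{t_1}|\chi U|_{H^{\sigma+1/2}}^2\,dt\le C\Big(1+\int_0^{t_2}|\chi'U|_{H^\sigma}^2\,dt\Big),\tag{3.3}
$$

where $C$ does not depend on the solution.

Take $\Theta\in C_c^\infty$ real, even and equal to $1$ near $0$. Put $L=\Theta(\delta D)\Lambda^s$ and $w=L\chi U$. The symbols of $L$ are bounded in the class of order $s$, uniformly in $\delta\in(0,1]$. We have

$$
\partial_tw=T_{A_*}w+T_{\chi_*(A_U-A_*)}w+F,
$$

where

$$
F=L\chi(\mathcal N(U)-T_{A_U}U)+[L\chi,T_{A_U}]U+T_{(1-\chi_*)(A_U-A_*)}L\chi U .
$$

The first term of $F$ is estimated by Lemma A.3. The operators in the other two terms have order $s+m-1$ by symbolic calculus, since $(1-\chi_*)\chi=0$. By pseudolocality they are smoothing on $(1-\chi')U$. Hence, uniformly in $\delta$,

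$$
|F|_{H^{-m/2}}+|w|_2\le C(1+|\chi'U|_{H^\sigma}).
$$

The operator $T_{A_*}$ agrees with $A_*(D)$ at high frequencies. With (3.1) and (3.2) we obtain

$$
\frac d{dt}(\mathfrak S(D)w,w)\ge c|w|_{H^{m/2}}^2-C(1+|\chi'U|_{H^\sigma}^2).
$$

Multiply by a smooth function of $t$ with values in $[0,1]$, equal to $1$ on $[0,t_1]$ and vanishing at $t_2$. Integrate, and let $\delta\to0$. Since $s+m/2=\sigma+1/2$, this gives (3.3).

**Step 4.** Iteration.

The first term of (3.3) is at least $-C|U_0|_{H^s}^2$. Start from the bound $|U|_{H^{s_0}}\le R$ and apply (3.3) repeatedly, with nested cutoffs and times. For every $\sigma\in s_0+\frac12\mathbb N$, every $\chi'\prec\chi_*$ and every $t_2<t_*$, we get

$$
\int_0^{t_2}|\chi'U|_{H^\sigma}^2\,dt\le C\big(|U_0|_{H^{\sigma-m/2}}\big).
$$

Insert this into (3.3) and discard the integral on the left. As $\sigma-m/2=s-1/2$, we find

$$
(\mathfrak S(D)\Lambda^s\chi U_0,\Lambda^s\chi U_0)\le C\big(|U_0|_{H^{s-1/2}}\big).\tag{3.4}
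$$

This holds for every smooth $U_0$ in an $H^S$ neighbourhood of $U_*$, with a right-hand side that is bounded on bounded sets.

**Step 5.** Contradiction.

Choose $\sigma$ so that $s\ge S+1$. Fix a frequency $k\ne0$ and a unit eigenvector $e_+$ of $A_*(k)$ for $\lambda_+(k)$. Fix a real bump function $a\not\equiv0$ with $\chi a=a$. Set

$$
U_0^N=U_*+N^{\frac12-s}\operatorname{Re}\big(ae^{iNk\cdot X}e_+\big).
$$

This sequence tends to $U_*$ in $H^S$ and is bounded in $H^{s-1/2}$. So the right-hand side of (3.4) stays bounded.

We have $e_+^*\mathfrak S(k)e_+=1$. The same identity holds for $\overline{e_+}$ at $-k$, because $A_*(-k)=\overline{A_*(k)}$. The left-hand side of (3.4) is therefore $\frac12N|k|^{2s}|a|_2^2+o(N)$. This is a contradiction for large $N$. ∎

### 3.2 The Craig–Sulem systems

Theorem 1.3 follows from Propositions 2.5, 2.6 and 3.1.

To prove Corollary 1.7, suppose that a subsequence of $U^{M,K}$ is bounded in $L^\infty([0,T];H^{s_0})$. The operators $J_K$ and $P_K$ are self-adjoint and tend strongly to the identity. The argument of Step 1 above then produces a limit in $L^\infty([0,T];H^{s_0})$ that solves (1.2) with datum $U_0$. Theorem 1.3 excludes this. ∎

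## 4 Convergence of the filtered scheme

In this section Hypotheses 1.5 are in force, and $G,B,V$ are those of the exact solution. We write $J=J_K$ and $P=P_K$, and we note that $JP=J$. Constants do not depend on $K$, $M$ or $t\in[0,T]$. The notation $O(K^{-\infty})$ means $O(K^{-n})$ for every $n$.

### 4.1 Linear stability

Guided by (2.3), we consider on $E_K$ the linear system $\partial_t\dot U=\mathcal L_K(t)\dot U$ given by

$$
\begin{cases}\partial_t\dot\zeta=P\big(G\dot\phi-\nabla\cdot(VJ\dot\zeta)\big),\\ \partial_t\dot\psi=-\dot\zeta-J\big(V\cdot\nabla\dot\psi-BG\dot\phi+B(\nabla\cdot V)J\dot\zeta\big),\end{cases}\qquad\dot\phi:=\dot\psi-BJ\dot\zeta.\tag{4.1}
$$

**Proposition 4.1.** *For $K$ large, the solutions of (4.1) satisfy $|\dot U(t)|_2\le CK^{1/2}|\dot U(t')|_2$ whenever $0\le t'\le t\le T$.*

*Proof.* The multipliers $J$ form a bounded family of pseudodifferential operators of order zero. All the orders below are therefore uniform in $K$.

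**Step 1.** The equation for $\dot\phi$.

Differentiate $\dot\phi$ in time, and use the identity

$$V\cdot\nabla(Bu)+B(\nabla\cdot V)u=(V\cdot\nabla B)u+B\nabla\cdot(Vu)$$

with $u=J\dot\zeta$. This gives

$$
\partial_t\dot\phi=-J(V\cdot\nabla\dot\phi)+[J,B]G\dot\phi-\mathfrak a\dot\zeta,\tag{4.2}
$$

where

$$
\mathfrak a=1+(\partial_tB)J+J(V\cdot\nabla B)J+[J,B]\nabla\cdot(VJ\,\cdot\,).
$$

The commutator $[J,B]$ has order $-1$, so $\mathfrak a$ has order zero. The terms of order one in $\dot\zeta$ have cancelled, as they do for the water waves equations.

**Step 2.** Properties of $\mathfrak a$.

The principal symbol of $\mathfrak a$ is $a(X,\xi/K)$, where

$$
a(X,\xi)=1+\omega\,\partial_tB+\omega^2\,V\cdot\nabla B+\omega\,(\nabla\omega\cdot\nabla B)(V\cdot\xi).
$$

The remainder has order $-1$, and its norm on $L^2$ is $O(1/K)$. The symbol $a$ is real, and Hypotheses 1.5 give $a\ge a_0>0$.

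Put $\mathfrak a_s=\frac12(\mathfrak a+\mathfrak a^*)$. Then $\mathfrak a-\mathfrak a_s$ has order $-1$. By the semiclassical Gårding inequality with parameter $1/K$ [24, Chapter 4], we have $\mathfrak a_s\ge a_0/2$ for $K$ large.

The symbols of $1-P$ and $J$ have supports at distance at least $K/2$, and $B,V\in H^\infty$. Hence

$$
(1-P)\nabla\cdot(VJ\,\cdot\,)\quad\text{and}\quad(1-P)(\mathfrak a_s-1)\quad\text{are }O(K^{-\infty})\text{ from }L^2\text{ to }H^1.\tag{4.3}
$$

Since $P\dot\zeta=\dot\zeta$, it follows that

$$
|(P\mathfrak a_s-\mathfrak a)\dot\zeta|_{H^1}\le C|\dot\zeta|_2.\tag{4.4}
$$

**Step 3.** The energy estimate.

Set

$$
\mathcal E=(\mathfrak a_s\dot\zeta,\dot\zeta)+((G+1)\dot\phi,\dot\phi).
$$

This is equivalent to $|\dot\zeta|_2^2+|\dot\phi|_{H^{1/2}}^2$. By (4.1) and (4.2),

$$
\begin{aligned}\tfrac12\tfrac d{dt}\mathcal E={}&((P\mathfrak a_s-\mathfrak a)\dot\zeta,G\dot\phi)\\&-(\mathfrak a_s\dot\zeta,P\nabla\cdot(VJ\dot\zeta))-((G+1)\dot\phi,J(V\cdot\nabla\dot\phi))\\&+((G+1)\dot\phi,[J,B]G\dot\phi)-(\dot\phi,\mathfrak a\dot\zeta)+\tfrac12((\partial_t\mathfrak a_s)\dot\zeta,\dot\zeta)+\tfrac12((\partial_tG)\dot\phi,\dot\phi).\end{aligned}
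$$

The first line is $O(\mathcal E)$ by (4.4).

In the second line, (4.3) allows us to remove $P$, and Proposition A.1 allows us to replace $G$ by $\ell(X,D)$, with errors $O(\mathcal E)$. What remains are the quadratic forms of two operators, of orders one and two, whose principal symbols are purely imaginary. Their symmetric parts have orders zero and one, so this line is $O(\mathcal E)$.

In the third line, $[J,B]G$ is bounded on $H^{1/2}$ and $\partial_t\mathfrak a_s$ is bounded on $L^2$. By Lemma 2.1, $\partial_tG$ is bounded from $H^{1/2}$ to $H^{-1/2}$. This line is also $O(\mathcal E)$.

Thus $\frac d{dt}\mathcal E\le C\mathcal E$. On $E_K$ we have $|\dot U|_2^2\le C\mathcal E\le C'K|\dot U|_2^2$, and the proposition follows. ∎

### 4.2 Consistency and convergence

*Proof of Theorem 1.6.* Let $\mathcal N_{M,K}$ be the right-hand side of (1.3). Let $\mathcal N_K$ be the same vector field with $\mathcal K$ in place of $[\mathcal K]_{\le M}$. Put $\kappa=1+d/2$. For $f\in P L^2$, Bernstein's inequality gives

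$$
|Jf|_W+|f|_{H^{1/2}}\le CK^\kappa|f|_2.\tag{4.5}
$$

**Step 1.** The truncation in $M$.

We have $J\zeta\to\zeta$ in $W^{1,\infty}$, uniformly on $[0,T]$. For $K$ large and a small $c_0>0$, consider the complex ball of $E_K$ with centre $PU(t)$ and $L^2$ radius $2c_0K^{-\kappa}$. By (4.5), every $(\zeta',\psi')$ in this ball satisfies $|J\zeta'|_W\le\frac25\theta$ and $|\psi'|_{H^{1/2}}\le C$.

By Lemma 2.1, the function $\mathcal K(J\zeta',\psi')$ is holomorphic and bounded there. It differs from its truncation at order $M$ by at most $C\theta^M$. On the ball of half the radius, Cauchy's inequalities give

$$
|\mathcal N_{M,K}-\mathcal N_K|_2\le CK^\kappa\theta^M,\qquad\|d^2\mathcal N_K\|\le CK^{3\kappa}.\tag{4.6}
$$

**Step 2.** The truncation in $K$.

The difference $(J\zeta,P\psi)-(\zeta,\psi)$ is $O(K^{-\infty})$ in $W^{1,\infty}\times H^{1/2}$. By Lemma 2.1, the first and second differentials of $\mathcal K$ at these two points differ by $O(K^{-\infty})$. By (4.5), the same is true of their restrictions to $E_K$, measured in $L^2$.

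Moreover $\delta_\zeta\mathcal K(\zeta,\psi)\in H^\infty$, so its image under $P-J$ is $O(K^{-\infty})$. Together with (2.3), this yields

$$
|\mathcal N_K(PU)-\partial_tPU|_2+\|d\mathcal N_K(PU)-\mathcal L_K(t)\|=O(K^{-\infty}).\tag{4.7}
$$

**Step 3.** The error estimate.

Let $e=U^{M,K}-PU$, so that $e(0)=0$. As long as $|e|_2\le K^{-3\kappa-1}$, estimates (4.6) and (4.7) show that $\partial_te=\mathcal L_K(t)e+g$, where for every $n$

$$
|g|_2\le C\big(K^{3\kappa}|e|_2^2+K^\kappa\theta^M\big)+C_nK^{-n}\le C\big(K^{-1}|e|_2+K^\kappa\theta^M\big)+C_nK^{-n}.
$$

By Duhamel's formula and Proposition 4.1, the term $K^{-1}|e|_2$ contributes at most $CTK^{-1/2}\sup|e|_2$. It can be absorbed when $K$ is large. Therefore

$$
\sup|e|_2\le C_nK^{\frac12-n}+CK^{\kappa+\frac12}\theta^M.\tag{4.8}
$$

The assumption on $M$ says that $\theta^M\le K^{-4\kappa-2}$. For a large fixed $n$, the right-hand side of (4.8) is then at most $CK^{-3\kappa-3/2}$. For $K\ge K_0$ this is less than $\frac12K^{-3\kappa-1}$. By continuity, the solution exists and satisfies (4.8) on all of $[0,T]$.

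Finally $|e|_{H^s}\le CK^s|e|_2$ and $|U-PU|_{H^s}=O(K^{-\infty})$. Since $\kappa+\frac12=\frac{d+3}2$, the theorem is proved. ∎

## 5 Ill-posedness of other full dispersion models

We prove Theorem 1.8 by applying Proposition 3.1.

### 5.1 Full dispersion Green–Naghdi system

The multipliers $\mathrm F_1$ and $\mathrm F_2$ are admissible. The operator $\mathrm F_2\Delta=-3(1-\mathrm F_1)$ has order zero and principal symbol $-3$. Linearizing (1.4), we find that it has order two, with

$$
A_U(X,\xi)=|\xi|^2\begin{pmatrix}b&h(1-h^2)\\0&-b\end{pmatrix},\qquad b=\tfrac12h^2\mathrm F_2\Delta\psi=-\tfrac32h^2(1-\mathrm F_1)\psi .
$$

Every point where $b\ne0$ is unstable. The symbol of $1-\mathrm F_1$ vanishes only at $\xi=0$, so the condition $b\not\equiv0$ defines a dense open set of data.

### 5.2 Whitham–Boussinesq system

In the unknowns $(\zeta,\Lambda\psi)$, system (1.5) has order one, with

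$$
A_U(X,\xi)=-i\,\nabla\psi\cdot\xi\;I_2+|\xi|\begin{pmatrix}0&\zeta\\-1&0\end{pmatrix}.
$$

The eigenvalues are $-i\nabla\psi\cdot\xi\pm|\xi|\sqrt{-\zeta}$. The unstable points are thus exactly those where $\zeta<0$. The change of unknowns only shifts $s_0$ by one. On $\mathbb R^d$, density follows by adding a small negative bump far away. ∎

## A Technical tools

**Proposition A.1** ([12], [13, Chapter 3]). *In finite depth, let $\zeta$ range over a bounded subset of $H^\infty$, with $1+\zeta\ge h_{\min}>0$. Then $G[\zeta]$ is symmetric and nonnegative, and $((G[\zeta]+1)f,f)$ is uniformly equivalent to $|f|_{H^{1/2}}^2$. Moreover $G[\zeta]-\ell(X,D)$ is uniformly bounded on $H^s$ for $s\in\{-\frac12,0,\frac12\}$, where $\ell$ is cut off near $\xi=0$.*

We write $T_f$ for Bony's paraproduct by $f$, and $R(f,g)=fg-T_fg-T_gf$. For a symbol $\sum_if_i(X)q_i(\xi)$, the associated operator is $\sum_iT_{f_i}q_i(D)$, with each $q_i$ cut off near $0$.

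**Proposition A.2** ([3], [16, Chapters 5 and 6]). *Let $p\in\mathbb N^*$.*

*(a) For every $s$, the norm of $T_f$ on $H^s$ is at most $C_s|f|_\infty$. If $f$ is constant or belongs to $C_c^\infty$, then $T_f-f$ is smoothing.*

*(b) Let $f,g\in W^{p,\infty}$ and let $q$ be a smooth symbol of order $m$. The operators*

$$T_fT_g-T_{fg}\qquad\text{and}\qquad q(D)T_f-\sum_{|\nu|<p}\frac1{\nu!}T_{D^\nu f}(\partial^\nu q)(D)$$

*have orders $-p$ and $m-p$. Their norms are controlled by the $W^{p,\infty}$ norms of $f,g$ and finitely many seminorms of $q$.*

*(c) If $s+p>0$, then $|R(f,g)|_{H^{s+p}}\le C|f|_{W^{p,\infty}}|g|_{H^s}$.*

These operations are also pseudolocal. If $\chi\prec\chi'$, then $\chi T_f(1-\chi')$ and $\chi q(D)(1-\chi')$ are smoothing. Likewise, $\chi R(f,g)-\chi R(\chi'f,\chi'g)$ is bounded in every $H^n$ by $C_n|f|_\infty|g|_\infty$. Indeed, the $j$-th dyadic block of $(1-\chi')u$ is $O(2^{-jn})$ near $\operatorname{supp}\chi$ for every $n$, together with all its derivatives. The non-smooth low frequency part of an admissible multiplier is itself smoothing.

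**Lemma A.3** (Local paralinearization). *Let $\partial_tU=\mathcal N(U)$ be a system of order $m$. There is an integer $s_0$ such that, for all $\sigma\ge s_0$, $R>0$ and $\chi\prec\chi'$,*

$$
|\chi(\mathcal N(U)-T_{A_U}U)|_{H^{\sigma-m+1}}\le C\big(1+|\chi'U|_{H^\sigma}\big)\quad\text{whenever }|U|_{H^{s_0}}\le R .
$$

*The constant $C$ depends on $\sigma$, $R$ and the cutoffs, but not on $U$.*

*Proof.* Let $p\ge1$ bound the weight of $\mathcal N$. For a subexpression $\mathcal T$ of weight $p'$, let $\varsigma_{\mathcal T}$ be the sum of the components of degree greater than $p'-p$ in the symbol of $d\mathcal T(U)$.

There are finitely many subexpressions, and finitely many coefficients in these symbols. Choose $s_0>p+d/2$ so large that all of them are bounded in $W^{p,\infty}$ in terms of $R$.

Say that a function $u$ is *controlled in $H^r$* if $|\chi u|_{H^r}\le C(1+|\chi'U|_{H^\sigma})$ for all $\chi\prec\chi'$. All the functions below are bounded in a fixed Sobolev space in terms of $R$. By pseudolocality and the use of intermediate cutoffs, each operator of order $k$ from Proposition A.2 therefore turns control in $H^r$ into control in $H^{r-k}$.

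We show by induction that

$$
\mathcal T(U)-T_{\varsigma_{\mathcal T}}U\ \text{ is controlled in }H^{\sigma-p'+p}.\tag{A.1}
$$

Note that (A.1) implies that $\mathcal T(U)$ is controlled in $H^{\sigma-p'}$.

Property (A.1) holds for the components of $U$, and it is preserved by linear combinations. It is preserved by an admissible multiplier because of (b), whose expansion is the usual composition formula for symbols.

Now let $f,g$ be subexpressions satisfying (A.1), with total weight $p'$, and write $fg=T_fg+T_gf+R(f,g)$. By (c) and pseudolocality, the remainder is controlled in $H^{\sigma-p'+p}$. By (a), (b) and the induction hypothesis, so is

$$T_fg+T_gf-T_{f\varsigma_g+g\varsigma_f}U.$$

The symbols $f\varsigma_g+g\varsigma_f$ and $\varsigma_{fg}$ differ by terms of degree at most $p'-p$. This proves (A.1) for $fg$.

It follows that $\mathcal N(U)-T_\varsigma U$ is controlled in $H^\sigma$, where $\varsigma$ collects the components of positive degree in the symbol of $d\mathcal N(U)$. The components of degree greater than $m$ vanish for $U\in H^\infty$ by assumption, hence for $U\in H^{s_0}$ by density. The component of degree $m$ is $A_U$. The others give an operator of order $m-1$, and the lemma follows. ∎
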